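\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem*{bigtheo}{Theorem}
\newtheorem*{bigconj}{Conjecture}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Fa}{\mathcal{F}^{a}}
\newcommand{\Fwa}{\mathcal{F}^{wa}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ad}{\mathrm{ad}}

\title{Quasi-compact fundamental domains in $p$-adic period spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

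\begin{abstract}
A local Shimura datum $(G,b,\mu)$ defines two open subspaces of a $p$-adic flag variety, the admissible locus and the weakly admissible locus. For $b$ basic, Chen, Fargues and Shen have conjectured that they are equal if and only if the admissible locus is covered by the translates of one quasi-compact open subset under the group $J_b$. We prove this conjecture for all reductive groups, and we remove the assumption that $b$ is basic. The proof shows that the weakly admissible locus always has a compact Hausdorff quotient, and that the admissible locus is the preimage of a dense open subset of this quotient. As an application, the supersingular tube of the Siegel variety of genus $g$ has a compact subset meeting all its Hecke orbits at $p$ if and only if $g \leq 2$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Consider an elliptic curve with good supersingular reduction over a $p$-adic field. Its Hasse invariant has a positive valuation, which can be arbitrarily small. If one divides the curve by its canonical subgroup sufficiently many times, this valuation becomes at least $1/2$ (\cite{Katz}). A closed disc inside each open supersingular disc therefore suffices to meet all the $p$-power isogeny classes. Reduction theory asks for which moduli spaces such a compact set exists.

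Gross and Hopkins (\cite{G-H}) have found one for the Lubin--Tate spaces. For the Drinfeld spaces, one uses the map to the Bruhat--Tits building (\cite{Dr}); in this case one has to translate also by the self-quasi-isogenies of the special fiber. Fargues (\cite{Fa_red}) has developed a reduction theory for $p$-divisible groups from the degree of finite flat group schemes. When the special fiber is simple up to isogeny, he proves that every Hecke orbit meets the locus where the $p$-torsion is semistable. Using these methods, Shen (\cite{Sh}) has constructed a relatively compact fundamental domain for the basic unitary Rapoport--Zink spaces of signature $(1,n-1)$.

\medskip

The Hecke orbits are the fibers of the period morphism, so the question is really about period domains. Let $F$ be a finite extension of $\mathbb{Q}_p$, $G$ a connected reductive group over $F$, $\mu$ a minuscule cocharacter, and $b$ an element whose class is in the Kottwitz set $B(G,\mu)$. The flag variety $\Fl$ attached to $\mu$ has two open subspaces
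$$\Fa \subset \Fwa \subset \Fl .$$
The weakly admissible locus $\Fwa$, introduced by Rapoport and Zink (\cite{R-Z}), is defined by linear algebra. The admissible locus $\Fa$ is the image of the period morphism; it has been constructed by Hartl (\cite{Ha}), Faltings (\cite{Fal}) and Kedlaya--Liu (\cite{K-L}). Both are stable under the $\sigma$-centralizer $J_b(F)$ of $b$. They have the same classical points, but are different in general. When $b$ is basic, Chen, Fargues and Shen (\cite{CFS}) have proved that they are equal exactly when $B(G,\mu)$ is fully Hodge--Newton decomposable. The non-basic case has been studied by Chen (\cite{Ch}). The following conjecture relates this equality to reduction theory.

\begin{bigconj}[\cite{CFS}, Conjecture 7.2]
Suppose that $b$ is basic. Then $\Fa = \Fwa$ if and only if there exists a quasi-compact open subset $U$ of the adic space $\Fa$ such that $J_b(F) \cdot U = \Fa$.
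\end{bigconj}

As far as we know, only special cases such as the ones above had been treated. We prove the conjecture in general, and for every $b$.

\begin{bigtheo}
Let $G$ be a connected reductive group over $F$, $\mu$ a minuscule cocharacter and $[b] \in B(G,\mu)$, not necessarily basic. The following conditions are equivalent.
\begin{itemize}
\item One has $\Fa = \Fwa$.
\item The adic space $\Fa$ is the union of the $J_b(F)$-translates of a quasi-compact open subset.
\item The local Shimura variety of infinite level is the union of the $G(F) \times J_b(F)$-translates of a quasi-compact open subset.
\end{itemize}
If they fail, the union of the translates of a quasi-compact subset of $\Fa$ is not even dense in $\Fa$.
\end{bigtheo}

The proof uses neither the classification of the fully Hodge--Newton decomposable pairs, nor the main theorem of \cite{CFS}. The result follows from a description of the orbits of $J_b(F)$ which holds for all data. We state it for Berkovich spaces.

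\begin{bigtheo}
Say that two points of $\Fwa$ are equivalent if the closures of their $J_b(F)$-orbits meet in $\Fwa$. This is an equivalence relation, and the quotient $Q$ is compact and Hausdorff. There is a compact subset of $\Fwa$ which meets every orbit. The admissible locus is the preimage of a dense open subset of $Q$.
\end{bigtheo}

Let us explain the argument. Since the work of Totaro (\cite{To}), weak admissibility is known to be a Hilbert--Mumford condition, in which only the $F$-rational cocharacters of $J_b$ are tested. We minimize a norm on each orbit of $J_b(F)$; the logarithm of this norm plays the role that the degree has in \cite{Fa_red}. The points where the minimum is attained form a compact set, and this gives one implication of the conjecture.

The difficulty in the other implication is that the action on $\Fwa$ is not proper, even modulo the center. A sequence of admissible points could a priori converge to a point of $\Fwa \setminus \Fa$, while suitable translates of these points stay in a compact subset of $\Fa$. We show that in such a situation the two limits have a common degeneration along $F$-rational cocharacters of weight zero (Proposition \ref{limits}). We then use the Fargues--Fontaine curve to show that such a degeneration neither creates nor destroys admissibility (Proposition \ref{degen}). The situation therefore cannot occur.

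Several ideas here are classical. Minimal vectors come from Kempf and Ness (\cite{K-N}). The use of the Cartan decomposition in Proposition \ref{minimum} is Richardson's proof of the Hilbert--Mumford criterion (see \cite{Bir}). The space $Q$ is an analogue of the quotient by a real reductive group studied by Richardson and Slodowy (\cite{R-S}). For split groups, and when all semistable points are stable, van der Put and Voskuil (\cite{P-V}) have used the building to construct equivariant affinoid coverings of the semistable locus.

\medskip

Combined with \cite{CFS} and the $p$-adic uniformization, the first theorem tells how far the property of elliptic curves recalled above extends.

\begin{bigtheo}
The tube of the supersingular locus in the Siegel variety of genus $g$ contains a compact subset meeting all its Hecke orbits at $p$ if and only if $g \leq 2$.
\end{bigtheo}

The first section deals with an arbitrary linear action of a $p$-adic reductive group on a projective Berkovich space. The second one applies this to period domains, and studies the degenerations of admissible points. The three theorems are proved in the last section.

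\section*{Notations}

Let $F$ be a finite extension of $\mathbb{Q}_p$ with uniformizer $\pi$. We write $\breve{F}$ for the completion of its maximal unramified extension, and $\sigma$ for the Frobenius of $\breve{F}$ over $F$. Reductive groups are connected. If $H$ is a group over $F$, a \emph{rational cocharacter} of $H$ is a morphism $\Gm \to H$ defined over $F$. If $S$ is a split torus and $a \in S(F)$, we denote by $\lambda_a$ the cocharacter of $S$ such that
$$|\chi(a)| = |\pi|^{\langle \chi , \lambda_a \rangle}$$
for all $\chi \in X^*(S)$.

Analytic spaces are Berkovich spaces, unless they carry the subscript $\ad$, which denotes the associated adic space. The completed residue field of a point $x$ is written $\mathcal{H}(x)$. A point is classical if this field is finite over the base field. All filtrations are decreasing.

\section{Minimal points} \label{general}

\subsection{Definitions}

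In this section, $H$ is a reductive group over $F$, $L$ is a complete valued extension of $F$, and $W$ is a nonzero algebraic representation of $H_L$ of finite dimension. Let $\mathbb{P}$ be the analytic space over $L$ of the lines in $W$. It is compact and Hausdorff. We fix a closed subset $X \subset \mathbb{P}$ stable under $H(F)$. For each $x \in \mathbb{P}$ we choose a generator $\tilde{x} \in W \otimes_L \mathcal{H}(x)$ of the corresponding line.

Let $S$ be a maximal split torus of $H$. By the Cartan decomposition (\cite{B-T} section 4.4), and since the centralizer of $S$ in $H(F)$ is compact modulo $S(F)$, there is a compact subset $\Omega \subset H(F)$ such that
\begin{equation} \label{cartan}
H(F) = \Omega \cdot S(F) \cdot \Omega .
\end{equation}
Let $W = \bigoplus_{\chi \in \Phi} W_\chi$ be the decomposition in weight spaces for $S$. We fix a basis of $W$ made of weight vectors, and write $\| \cdot \|$ for the maximum norm in this basis, over any valued extension of $L$.

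The topology of $\mathbb{P}$ is the coarsest one for which the functions $x \mapsto |f(\tilde{x})| / \|\tilde{x}\|^{\deg f}$ are continuous, where $f$ runs through the homogeneous polynomials on $W$. The coefficients of $f \circ g$ depend continuously on $g$, so the action $H(F) \times \mathbb{P} \to \mathbb{P}$ is continuous. The functions
$$c_\chi(x) := \frac{\| \tilde{x}_\chi \|}{\| \tilde{x} \|} \in [0,1]$$
are continuous as well, $\tilde{x}_\chi$ being the component of weight $\chi$. We set $\Phi(x) := \{ \chi \in \Phi , \ c_\chi(x) \neq 0 \}$.

Let $\lambda$ be a rational cocharacter of $H$. We write $w(x,\lambda)$ for the smallest weight of $\lambda$ which occurs in $\tilde{x}$, and $x_\lambda \in \mathbb{P}$ for the point defined by the component of $\tilde{x}$ of that weight. One has
\begin{equation} \label{limit}
x_\lambda = \lim_{n \to + \infty} \lambda(\pi^n) x ,
\end{equation}
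so $x_\lambda$ is in the closure of the orbit of $x$. For $g \in H(F)$, one has $w(gx, g \lambda g^{-1}) = w(x,\lambda)$ and $(gx)_{g \lambda g^{-1}} = g x_\lambda$.

\begin{defi}
A point $x \in X$ is \emph{semistable} if $w(x,\lambda) \leq 0$ for every rational cocharacter $\lambda$ of $H$. We denote by $X^{ss}$ the set of these points. A \emph{degeneration} of a semistable point $x$ is a point $x_\lambda$, where $\lambda$ is a rational cocharacter such that $w(x,\lambda) = 0$.
\end{defi}

The set $X^{ss}$ is stable under $H(F)$. Applying the definition to $\lambda_a$, one sees that
\begin{equation} \label{torus}
\max_{\chi \in \Phi(x)} |\chi(a)| \geq 1 \qquad \text{for all } x \in X^{ss} \text{ and } a \in S(F) .
\end{equation}

\begin{defi}
A point $x \in X$ is \emph{minimal} if $\| g \tilde{x} \| \geq \| \tilde{x} \|$ for all $g \in H(F)$. We denote by $D$ the set of minimal points.
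\end{defi}

\subsection{Existence of minimal points}

\begin{prop} \label{minimum}
A point $x \in X$ is semistable if and only if $\inf_{g \in H(F)} \| g \tilde{x} \| > 0$. In this case the infimum is attained.
\end{prop}

\begin{proof}
If $w(x,\lambda) > 0$, then $\lambda(\pi^n) \tilde{x}$ tends to $0$, and the infimum is zero.

Suppose conversely that $g_n \tilde{x}$ tends to $0$. Write $g_n = u_n a_n v_n$ according to \eqref{cartan}. We may assume that $v_n$ converges to some $v \in \Omega$. The operators $u_n^{-1}$ are bounded, so $a_n v_n \tilde{x}$ tends to $0$. For $\chi \in \Phi(vx)$, its component of weight $\chi$ is $\chi(a_n) (v_n \tilde{x})_\chi$, and $(v_n \tilde{x})_\chi$ has a nonzero limit. Hence for $n$ large one has $|\chi(a_n)| < 1$ for all $\chi \in \Phi(vx)$. By \eqref{torus} the point $vx$ is not semistable, and neither is $x$.

Finally, the orbit map can be written $g \tilde{x} = \sum_k \varphi_k(g) e_k$, with finitely many $\varphi_k \in F[H]$ and $e_k \in W \otimes_L \mathcal{H}(x)$. The orbit $H(F) \tilde{x}$ is thus contained in a normed $F$-vector space of finite dimension. In this space, the set of vectors $e$ with $\varepsilon \leq \| e \| \leq \| \tilde{x} \|$ is compact for every $\varepsilon > 0$. The norm is locally constant on it, and so takes finitely many values. A positive infimum is therefore attained.
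\end{proof}

\begin{coro} \label{domain}
The set $D$ is compact, and $X^{ss} = H(F) \cdot D$. A degeneration of a semistable point is semistable.
\end{coro}

\begin{proof}
The set $D$ is defined by closed conditions in $X$, and the equality is a restatement of the proposition. Let $x$ be semistable and $w(x,\lambda)=0$. Then $\lambda(\pi^n) \tilde{x}$ converges to a vector $\tilde{x}_0$ which defines $x_\lambda$. For all $g \in H(F)$ one gets
$$\| g \tilde{x}_0 \| = \lim_n \| g \lambda(\pi^n) \tilde{x} \| \geq \inf_{h \in H(F)} \| h \tilde{x} \| > 0 ,$$
so $x_\lambda$ is semistable.
\end{proof}

\subsection{Limits of orbits}

Let $R$ be the closure in $X^{ss} \times X^{ss}$ of the set of pairs $(x,gx)$, with $x \in X^{ss}$ and $g \in H(F)$. The next proposition is our substitute for the properness of the action.

\begin{prop} \label{limits}
If $(x,y) \in R$, then some degeneration of $x$ and some degeneration of $y$ are in the same $H(F)$-orbit.
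\end{prop}

\begin{proof}
There are nets $(x_i)$ in $X^{ss}$ and $(g_i)$ in $H(F)$ such that $x_i \to x$ and $g_i x_i \to y$. Write $g_i = u_i a_i v_i$ according to \eqref{cartan}. The space $\Omega^2 \times \mathbb{P}^1(F)^{X^*(S)}$ is compact. After passing to a subnet, we may thus assume that $u_i \to u$, that $v_i \to v$, and that $\chi(a_i)$ has a limit $\chi_\infty \in F \cup \{ \infty \}$ for each $\chi \in X^*(S)$. The statement only depends on the orbits of $x$ and $y$. Replacing $x_i$, $x$, $y$ by $v_i x_i$, $vx$, $u^{-1} y$, we are reduced to the case where
$$x_i \to x \quad \text{and} \quad a_i x_i \to y .$$

We first bound the ratios $t_i := \| a_i \tilde{x}_i \| / \| \tilde{x}_i \|$. For all $\chi \in \Phi$ one has
$$t_i \, c_\chi(a_i x_i) = |\chi(a_i)| \, c_\chi(x_i) .$$
The functions $c_\chi$ are continuous and at most $1$. There is therefore a constant $A \geq 1$ such that, for $i$ large,
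$$|\chi(a_i)| \leq A t_i \quad \text{if } \chi \in \Phi(x), \qquad |\chi(a_i)| \geq A^{-1} t_i \quad \text{if } \chi \in \Phi(y) .$$
The inequality \eqref{torus} for $x$ and $a_i$ gives $t_i \geq A^{-1}$. The same inequality for $y$ and $a_i^{-1}$ gives $t_i \leq A$. It follows that
\begin{equation} \label{signs}
\chi_\infty \neq \infty \quad \text{if } \chi \in \Phi(x), \qquad \chi_\infty \neq 0 \quad \text{if } \chi \in \Phi(y) .
\end{equation}

We now construct the cocharacter. The set $\Lambda$ of the characters $\chi$ with $\chi_\infty \in F^\times$ is a subgroup of $X^*(S)$ with torsion-free quotient. The choice of a complement gives a decomposition $S = S' \times S''$, in which $\Lambda = X^*(S')$ is the group of characters trivial on $S''$. Write $a_i = a_i' a_i''$. By the definition of $\Lambda$, the net $(a_i')$ converges to an element $a' \in S'(F)$. Consequently $\chi(a_i'')$ tends to $0$ if $\chi_\infty = 0$, is equal to $1$ if $\chi \in \Lambda$, and tends to $\infty$ if $\chi_\infty = \infty$. Since $\Phi$ is finite, we can fix a large index $i_0$ such that $\lambda := \lambda_{a''_{i_0}}$ satisfies, for all $\chi \in \Phi$,
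$$\langle \chi, \lambda \rangle > 0 \ \text{ if } \chi_\infty = 0, \qquad \langle \chi, \lambda \rangle = 0 \ \text{ if } \chi \in \Lambda, \qquad \langle \chi, \lambda \rangle < 0 \ \text{ if } \chi_\infty = \infty .$$
By \eqref{signs}, one has $w(x,\lambda) \geq 0$ and $w(y,\lambda^{-1}) \geq 0$. Both points are semistable, so these two integers are zero. Thus $x_\lambda$ is a degeneration of $x$, and $y_{\lambda^{-1}}$ is a degeneration of $y$.

It remains to compare them. The projection of $W$ onto $\bigoplus_{\chi \in \Phi \cap \Lambda} W_\chi$ defines a continuous map $\mathrm{pr}$ from an open subset of $\mathbb{P}$ to $\mathbb{P}$. This open subset contains $x$ and $y$, and one has $\mathrm{pr}(x) = x_\lambda$ and $\mathrm{pr}(y) = y_{\lambda^{-1}}$. The projection commutes with $S$, and $S''$ acts trivially on its image. For $i$ large we thus have
$$\mathrm{pr}(a_i x_i) = a_i' \, \mathrm{pr}(x_i) .$$
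Passing to the limit gives $y_{\lambda^{-1}} = a' x_\lambda$.
\end{proof}

\subsection{The quotient}

For $x \in X^{ss}$, let $O(x)$ be the closure of $H(F) x$ in $X^{ss}$. It is stable under $H(F)$, it contains the degenerations of $x$, and it contains $O(z)$ for all $z \in O(x)$. By the definition of $R$ one has
\begin{equation} \label{square}
O(x) \times O(x) \subset R .
\end{equation}

\begin{defi}
For $x,y \in X^{ss}$, we write $x \sim y$ if $O(x) \cap O(y)$ is not empty.
\end{defi}

Proposition \ref{limits} shows that $x \sim y$ whenever $(x,y) \in R$.

\begin{prop} \label{quotient}
The relation $\sim$ is an equivalence relation with closed graph. The quotient space $X^{ss} / \! \sim$ is compact and Hausdorff.
\end{prop}

\begin{proof}
The relation is reflexive and symmetric. Suppose that $x \sim y$ and $y \sim z$, and take $y_1 \in O(x) \cap O(y)$ and $y_2 \in O(y) \cap O(z)$. By \eqref{square} the pair $(y_1,y_2)$ is in $R$, so $O(y_1)$ meets $O(y_2)$. These sets are contained respectively in $O(x)$ and $O(z)$, hence $x \sim z$.

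Let $x_i \sim y_i$ be nets converging to $x$ and $y$ in $X^{ss}$. The set $O(x_i) \cap O(y_i)$ is non-empty and stable under $H(F)$. By Corollary \ref{domain} it contains a point $z_i$ of $D$, and we may assume that $z_i$ converges to some $z \in D$. The pairs $(x_i,z_i)$ and $(y_i,z_i)$ are in $R$ by \eqref{square}. Their limits $(x,z)$ and $(y,z)$ are then in $R$ too. Thus $x \sim z \sim y$, and the graph is closed.

Let $Q$ be the quotient of $D$ by $\sim$. It is the quotient of a compact Hausdorff space by an equivalence relation with closed graph, so it is compact and Hausdorff. Since $D$ meets all the classes, we get a map $q : X^{ss} \to Q$ whose fibers are the classes. Let $Z \subset Q$ be closed, and let $Z_D$ be its preimage in $D$. Then $q^{-1}(Z)$ is the first projection of the closed subset $\{ (x,z), \ x \sim z \}$ of $X^{ss} \times Z_D$. It is closed because $Z_D$ is compact. So $q$ is continuous. Its restriction to $D$ is a quotient map, hence so is $q$.
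\end{proof}

\begin{prop} \label{saturated}
Let $Y$ be an open subset of $X^{ss}$ stable under $H(F)$. Suppose that $Y$ contains the degenerations of all its points. Then $Y$ is a union of equivalence classes.
\end{prop}

\begin{proof}
Since $Y$ is open and stable, a semistable point $z$ belongs to $Y$ as soon as $O(z)$ meets $Y$. Let $x \in Y$ and $y \sim x$, and take $z \in O(x) \cap O(y)$. The pair $(x,z)$ is in $R$ by \eqref{square}. By Proposition \ref{limits}, a degeneration of $z$ is a translate of a degeneration of $x$, and is therefore in $Y$. Hence $z \in Y$, and then $y \in Y$.
\end{proof}

\section{Period domains}

\subsection{Definitions} \label{recall}

From now on, $G$ is a reductive group over $F$, and $\mu$ is a geometric conjugacy class of minuscule cocharacters, with field of definition $E$. We put $\breve{E} = E \breve{F}$. We fix $b \in G(\breve{F})$ with $[b] \in B(G,\mu)$.

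Each representation $(V,\rho)$ of $G$ over $F$ gives an isocrystal $N_V := (V \otimes_F \breve{F}, \rho(b) \sigma)$. The group $J := J_b$ of the automorphisms of the tensor functor $V \mapsto N_V$ is reductive over $F$, and $J_{\breve{F}}$ is the centralizer in $G_{\breve{F}}$ of the slope morphism $\nu_b$ (\cite{R-Z} chapter 1).

Let $\Fl$ be the analytic flag variety over $\breve{E}$ attached to $\mu$. A point $x$ with values in a field $K$ defines filtrations $\Fil_x$ on the spaces $V \otimes_F K$. If $K$ is algebraically closed, they are split by a cocharacter in the class $\mu$: the space $\Fil^i_x$ is the sum of its weight spaces of weight at least $i$. The degree of a filtered isocrystal $N'$ is
$$\deg N' := t_H(N') - t_N(N') ,$$
where $t_H$ is the sum of the jumps of the filtration and $t_N$ the sum of the slopes, both counted with multiplicities. For a subquotient of $N_V$ with the filtration induced by $x$, we write $\deg_x$. As $[b] \in B(G,\mu)$, one has $\deg_x N_V = 0$ for all $V$.

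\begin{defi}
A point $x \in \Fl$ is \emph{weakly admissible} if $\deg_x N' \leq 0$ for every $V$ and every subisocrystal $N' \subset N_V$. These points form an open subset $\Fwa$.
\end{defi}

Let $C$ be a complete algebraically closed extension of $\breve{E}$. The Fargues--Fontaine curve attached to $F$ and $C^\flat$ (\cite{F-F}) has a closed point $\infty$ with residue field $C$. We write $B^+ = B_{dR}^+(C)$ for its completed local ring, and $\xi$ for a uniformizer. An isocrystal $N'$ defines a vector bundle of degree $-t_N(N')$ on the curve, whose completion at $\infty$ is $N' \otimes_{\breve{F}} B^+$.

Let $x \in \Fl(C)$. Choose a cocharacter splitting $\Fil_x$, and lift it to a cocharacter $\tilde{\mu}$ of $G_{B^+}$. Because $\mu$ is minuscule, the lattice
$$\Xi_x(V) := \tilde{\mu}(\xi)^{-1} (N_V \otimes_{\breve{F}} B^+)$$
depends only on $x$ (\cite{C-S} section 3.4). Let $\E_x(V)$ be the modification at $\infty$ of the bundle of $N_V$ given by this lattice. The functor $V \mapsto \E_x(V)$ is a $G$-bundle $\E_x$.

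\begin{defi}
The point $x$ is \emph{admissible} if the $G$-bundle $\E_x$ is trivial. This only depends on the image of $x$ in $\Fl$, and we denote by $\Fa$ the set of admissible points.
\end{defi}

Let $\mathfrak{g}$ be the adjoint representation of $G$. We will use the following known results, for which we refer to \cite{CFS} section 3.
\begin{enumerate}
\item[(A1)] The set $\Fa$ is open, stable under $J(F)$, and contained in $\Fwa$. The openness is due to Kedlaya and Liu (\cite{K-L}). The adic spaces $\Fa_{\ad}$ and $\Fwa_{\ad}$ are the preimages of $\Fa$ and $\Fwa$ under the continuous surjection $r : \Fl_{\ad} \to \Fl$.
\item[(A2)] Every classical point of $\Fwa$ is admissible. This is the theorem of Colmez and Fontaine (\cite{C-F}).
\item[(A3)] A point $x$ is admissible if and only if the vector bundle $\E_x(\mathfrak{g})$ is semistable. Indeed, by Fargues' classification (\cite{Fa_tor}), $\E_x$ comes from a class in $B(G)$. Its Kottwitz invariant is zero because $[b] \in B(G,\mu)$. It is thus trivial if and only if it is basic, that is to say if and only if its adjoint isocrystal is isoclinic.
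\item[(A4)] The local Shimura variety of infinite level $\M_\infty$ is a locally spatial diamond with an action of $G(F) \times J(F)$. The period morphism $\M_\infty \to \Fa_{\ad}$ is a $J(F)$-equivariant pro-\'etale $G(F)$-torsor (see also \cite{S-W} lectures 23 and 24). On topological spaces it is thus open and surjective, and its fibers are the orbits of $G(F)$.
\end{enumerate}

\subsection{Weak admissibility and semistability} \label{linearization}

We will write $N$ for $N_{\mathfrak{g}}$. A rational cocharacter $\lambda$ of $J$ decomposes $N$ into weight spaces $N_j$, which are subisocrystals. Let $\Fil^i_\lambda N := \bigoplus_{j \geq i} N_j$, with graded pieces $\gr^j_\lambda N$. For $x \in \Fl$ we set
\begin{equation} \label{abel}
d(x,\lambda) := \sum_{j} j \, \deg_x (\gr^j_\lambda N) = \sum_{i \in \mathbb{Z}} \deg_x (\Fil^i_\lambda N) .
\end{equation}
The last sum is finite, and the two sums are equal, because the degree is additive and $\deg_x N = 0$.

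The next statement is a form of Totaro's criterion (\cite{To}, see also \cite{DOR} section 9.7). We recall how it follows from the theorem of Faltings and Totaro, which says that the Harder--Narasimhan filtrations of filtered isocrystals are compatible with tensor products.

\begin{prop} \label{totaro}
A point $x \in \Fl$ is weakly admissible if and only if $d(x,\lambda) \leq 0$ for every rational cocharacter $\lambda$ of $J$.
\end{prop}

\begin{proof}
The condition is necessary by \eqref{abel}. Suppose that it holds. The Harder--Narasimhan filtrations of the objects $(N_V, \Fil_x)$ form a tensor filtration by subisocrystals. Let $P \subset G_{\breve{F}}$ be the corresponding parabolic subgroup. It is stable under $\mathrm{Int}(b) \circ \sigma$, and $\nu_b$ factors through it. Therefore $P \cap J_{\breve{F}}$ comes from a parabolic subgroup of $J$; let $T$ be a maximal $F$-torus of the latter. The torus $T_{\breve{F}}$ is maximal in $P$, so the filtration has a unique splitting in $X_*(T) \otimes \mathbb{Q}$. By uniqueness, this splitting is defined over $F$. Write it $\lambda / n$, with $\lambda$ a rational cocharacter and $n \geq 1$.

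The object $\gr^j_\lambda N$ has degree $(j/n) \dim N_j$, so $d(x,\lambda) = \frac{1}{n} \sum_j j^2 \dim N_j$. The hypothesis forces $\lambda$ to be central in $G$. Moreover $\lambda$ is killed by every character of $G$ defined over $F$, since $N_V$ has degree zero when $V$ has dimension one. Thus $\lambda$ is trivial. All the objects $(N_V, \Fil_x)$ are then semistable of degree zero, which means that $x$ is weakly admissible.
\end{proof}

We now make the link with section \ref{general}. The jumps of $\Fil_x$ on $N$ are in $\{-1,0,1\}$. Let $r_0$ and $r_1$ be the dimensions of $\Fil^0_x$ and $\Fil^1_x$. Let $N = \bigoplus_s N^{(s)}$ be the slope decomposition, and let $m \geq 1$ be an integer such that all the numbers $ms$ are integers. We define
$$W := \left( \textstyle{\bigwedge^{r_0}} N \otimes \bigwedge^{r_1} N \right)^{\otimes m} \otimes \bigotimes_s \left( \det N^{(s)} \right)^{\otimes (-ms)} \otimes_{\breve{F}} \breve{E} .$$
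This is a representation of $J_{\breve{E}}$. We send $x \in \Fl$ to the line
$$\left( \det \Fil^0_x \otimes \det \Fil^1_x \right)^{\otimes m} \otimes \bigotimes_s \left( \det N^{(s)} \right)^{\otimes (-ms)} .$$
Since $\Fil^0_x$ is the Lie algebra of the stabilizer of $x$, this is a $J(F)$-equivariant closed immersion of $\Fl$ in the space of lines of $W$. We can therefore apply section \ref{general} with $H = J$, $L = \breve{E}$ and $X = \Fl$.

\begin{prop} \label{weight}
One has $w(x,\lambda) = m \, d(x,\lambda)$ for all $x \in \Fl$ and all rational cocharacters $\lambda$ of $J$. In particular, $\Fl^{ss} = \Fwa$.
\end{prop}

\begin{proof}
Choose a basis of $\Fil^i_x$ adapted to the filtration induced by $\Fil_\lambda$. Taking the wedge product, one sees that the smallest weight of $\lambda$ in the line $\det \Fil^i_x$ is $\sum_j j \dim \Fil^i_x (\gr^j_\lambda N)$. As the jumps are in $\{-1,0,1\}$, one has
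$$\dim \Fil^0_x (\gr^j_\lambda N) + \dim \Fil^1_x (\gr^j_\lambda N) = t_H(\gr^j_\lambda N) + \dim N_j .$$
The adjoint representation has trivial determinant, so $\sum_j j \dim N_j = 0$. The first factor of the line thus contributes $m \sum_j j \, t_H(\gr^j_\lambda N)$. On the second factor, $\lambda$ acts with the weight
$$- m \sum_{s,j} s j \dim (N^{(s)} \cap N_j) = - m \sum_j j \, t_N(N_j) .$$
The sum is $m \, d(x,\lambda)$. The last assertion follows from Proposition \ref{totaro}.
\end{proof}

\subsection{Degeneration of admissible points}

Passing from $x$ to $x_\lambda$ replaces the modified bundle by a graded bundle. The following lemma is a variant of the description of the Levi quotient of a modification given in \cite{CFS} section 2.

\begin{lemm} \label{graded}
Let $x \in \Fl(C)$, and let $\lambda$ be a rational cocharacter of $J$. The bundle $\E_x(\mathfrak{g})$ has a finite filtration by subbundles $(\E^i)_{i \in \mathbb{Z}}$ such that
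$$\deg \E^i = \deg_x (\Fil^i_\lambda N) \quad \text{and} \quad \bigoplus_i \E^i / \E^{i+1} \simeq \E_{x_\lambda}(\mathfrak{g}) .$$
\end{lemm}

\begin{proof}
View $\lambda$ as a cocharacter of $G_{\breve{F}}$. Let $P_\lambda = M_\lambda U_\lambda$ be the associated parabolic subgroup: $M_\lambda$ is the centralizer of $\lambda$, and $U_\lambda$ consists of the elements $u$ such that $\lambda(t) u \lambda(t)^{-1}$ tends to $1$ when $t \to 0$. The group $U_\lambda$ respects $\Fil_\lambda N$ and acts trivially on the graded pieces.

Over $C$, the group $P_\lambda$ and the stabilizer of $x$ contain a common maximal torus. It can be written $u T u^{-1}$, with $u \in U_\lambda(C)$ and $T$ a maximal torus of $M_{\lambda,C}$. The point $x_0 := u^{-1} x$ is fixed by $T$, so $\Fil_{x_0}$ is split by a cocharacter $\mu_0$ of $T$. Since $\lambda$ factors through $T$, the point $\lambda(t) x = \lambda(t) u \lambda(t)^{-1} x_0$ tends to $x_0$. Hence $x_0 = x_\lambda$.

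By smoothness, we can lift $u$ to $\tilde{u} \in U_\lambda(B^+)$, and $\mu_0$ to a cocharacter $\tilde{\mu}_0$ of $M_{\lambda,B^+}$. The cocharacter $\tilde{u} \tilde{\mu}_0 \tilde{u}^{-1}$ lifts a splitting of $\Fil_x$. We obtain
$$\Xi_{x_0}(\mathfrak{g}) = \bigoplus_j \tilde{\mu}_0(\xi)^{-1} (N_j \otimes B^+) \quad \text{and} \quad \Xi_x(\mathfrak{g}) = \tilde{u} \, \Xi_{x_0}(\mathfrak{g}) .$$
Let $\E^i$ be the modification of the bundle of $\Fil^i_\lambda N$ by the lattice $\Xi_x(\mathfrak{g}) \cap (\Fil^i_\lambda N \otimes B^+[1/\xi])$. It is a subbundle of $\E_x(\mathfrak{g})$. Since $\tilde{u}$ acts trivially on the graded pieces, $\E^j / \E^{j+1}$ is the modification of the bundle of $N_j$ by $\tilde{\mu}_0(\xi)^{-1} (N_j \otimes B^+)$. This gives the isomorphism. It also shows that $\E^j / \E^{j+1}$ has degree $\deg_{x_0} N_j$. This number is $\deg_x (\gr^j_\lambda N)$ because $x = u x_0$, and the formula for $\deg \E^i$ follows.
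\end{proof}

\begin{prop} \label{degen}
Let $x \in \Fwa$, and let $x_\lambda$ be a degeneration of $x$. Then $x$ is admissible if and only if $x_\lambda$ is admissible.
\end{prop}

\begin{proof}
If $x_\lambda$ is admissible, then so is $x$, by \eqref{limit} and (A1).

Suppose that $x$ is admissible, and choose a geometric point above it. By (A3), the bundle $\E_x(\mathfrak{g})$ is semistable of degree zero. The subbundles of Lemma \ref{graded} thus satisfy $\deg \E^i \leq 0$. On the other hand, \eqref{abel} and Proposition \ref{weight} give
$$\sum_i \deg \E^i = d(x,\lambda) = 0 .$$
All the $\E^i$ have therefore degree zero. The preimage in $\E^i$ of a subbundle of $\E^i / \E^{i+1}$ of positive degree would be a subbundle of $\E_x(\mathfrak{g})$ of positive degree. So each nonzero quotient $\E^i / \E^{i+1}$ is semistable of degree zero. Their direct sum $\E_{x_\lambda}(\mathfrak{g})$ is then semistable, and $x_\lambda$ is admissible by (A3).
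\end{proof}

\section{Fundamental domains}

\subsection{The main results}

We keep the datum $(G,b,\mu)$ of section \ref{recall}. The set $D$ of minimal points and the relation $\sim$ on $\Fwa$ are those given by section \ref{linearization}.

\begin{theo} \label{structure}
The set $D$ is a compact subset of $\Fwa$, and $J(F) \cdot D = \Fwa$. The quotient $Q := \Fwa / \! \sim$ is compact and Hausdorff. If $q : \Fwa \to Q$ is the projection, there is a dense open subset $Q^a \subset Q$ such that $\Fa = q^{-1}(Q^a)$.
\end{theo}

\begin{theo} \label{main}
The following conditions are equivalent.
\begin{enumerate}
\item One has $\Fa = \Fwa$.
\item There is a compact subset $K \subset \Fa$ such that $J(F) \cdot K = \Fa$.
\item There is a compact subset $K \subset \Fa$ such that $J(F) \cdot K$ is dense in $\Fa$.
\item There is a quasi-compact open subset $U \subset \Fa_{\ad}$ such that $J(F) \cdot U = \Fa_{\ad}$.
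\item There is a quasi-compact open subset $U_\infty \subset \M_\infty$ such that $(G(F) \times J(F)) \cdot U_\infty = \M_\infty$.
\end{enumerate}
\end{theo}

The conjecture of the introduction is the equivalence between (1) and (4) for $b$ basic.

\begin{rema} \label{list}
Suppose that $b$ is basic. By the main theorem of \cite{CFS}, condition (1) holds if and only if $B(G,\mu)$ is fully Hodge--Newton decomposable. These pairs have been classified by G\"ortz, He and Nie (\cite{GHN}). For $G = \mathrm{GL}_n$ and $\mu = (1^d,0^{n-d})$ with $0<d<n$, the conditions of the theorem hold exactly when $d = 1$, $d = n-1$ or $(n,d) = (4,2)$. For $G = \mathrm{GSp}_{2g}$ with the Siegel cocharacter, they hold exactly when $g \leq 2$.
\end{rema}

\begin{rema}
The classical points are dense in $\Fa$. By condition (3), if $\Fa \neq \Fwa$, then no compact subset of $\Fa$ meets the orbits of all the classical points. The difference between the two loci can thus be detected by the orbits of classical points, although it contains no such point.
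\end{rema}

\begin{rema}
One cannot require in (4) that $\{ g \in J(F), \ gU \cap U \neq \emptyset \}$ be bounded modulo the center. For the basic datum with $(n,d) = (4,2)$, the direct sum of two admissible points for $\mathrm{GL}_2$ is admissible, and is fixed by a split torus of $J$ which is not central.
\end{rema}

\subsection{Proof of the theorems}

We start with Theorem \ref{structure}. By Proposition \ref{weight} one has $\Fwa = \Fl^{ss}$. The assertions on $D$ and $Q$ are then Corollary \ref{domain} and Proposition \ref{quotient}.

The subset $\Fa$ is open and stable under $J(F)$ by (A1), and it contains the degenerations of its points by Proposition \ref{degen}. Proposition \ref{saturated} shows that $\Fa = q^{-1}(Q^a)$, with $Q^a := q(\Fa)$. This set is open by the definition of the quotient topology. Every non-empty open subset of $\Fl$ contains a classical point (\cite{Be} Proposition 2.1.15). Since $\Fwa$ is open, (A2) implies that $\Fa$ is dense in $\Fwa$. Hence $Q^a$ is dense in $Q$. This proves Theorem \ref{structure}.

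\medskip

Let us now prove Theorem \ref{main}. If (1) holds, then (2) holds with $K = D$. It is clear that (2) implies (3).

Suppose that (3) holds. As $\Fa$ is dense in $\Fwa$, the set $q(K) = q(J(F) \cdot K)$ is dense in $Q$. It is also compact, and $Q$ is Hausdorff, so $q(K) = Q$. But $q(K)$ is contained in $Q^a$. Thus $Q^a = Q$, and
$$\Fa = q^{-1}(Q^a) = \Fwa .$$
The first three conditions are therefore equivalent.

If $U$ is as in (4), then $K = r(U)$ satisfies (2). Conversely, let $K$ be as in (2). The set $r^{-1}(K)$ is closed in the quasi-compact space $\Fl_{\ad}$, hence quasi-compact. It is contained in $\Fa_{\ad}$, and its translates cover $r^{-1}(\Fa) = \Fa_{\ad}$. Cover it by finitely many affinoid open subsets of $\Fa_{\ad}$; their union $U$ satisfies (4).

Finally, we use (A4). If $U_\infty$ is as in (5), its image under the period morphism satisfies (4). Conversely, let $U$ be as in (4). The images of the quasi-compact open subsets of $\M_\infty$ form an open covering of $\Fa_{\ad}$, and finitely many of them cover $U$. Let $U_\infty$ be the union of the corresponding subsets of $\M_\infty$. Then $G(F) \cdot U_\infty$ contains the preimage of $U$, so $U_\infty$ satisfies (5). This ends the proof of Theorem \ref{main}. \qed

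\subsection{The supersingular locus of the Siegel variety}

Consider the moduli space over $\breve{\mathbb{Z}}_p$ of principally polarized abelian varieties of dimension $g \geq 1$, with a sufficiently small level structure away from $p$. Let $\mathcal{T}$ be the tube of the supersingular locus, that is to say the generic fiber of the formal completion along this locus. A Hecke orbit at $p$ is an orbit under the correspondences defined by the $p$-power isogenies which respect the polarizations up to a scalar.

\begin{theo}
There is a compact subset of $\mathcal{T}$ which meets all the Hecke orbits at $p$ in $\mathcal{T}$ if and only if $g \leq 2$.
\end{theo}

\begin{proof}
Take $F = \mathbb{Q}_p$, $G = \mathrm{GSp}_{2g}$ with the Siegel cocharacter, and $b$ basic. Let $\M$ be the generic fiber of the corresponding Rapoport--Zink space. By the uniformization theorem (\cite{R-Z} Theorem 6.30), the space $\mathcal{T}$ is a finite non-empty disjoint union of quotients $\Gamma \backslash \M$, compatibly with the Hecke correspondences at $p$. Here each $\Gamma$ is a discrete subgroup of $J(\mathbb{Q}_p)$, cocompact modulo the center. The period morphism $\M \to \Fa$ is \'etale and surjective, and its fibers are the Hecke orbits. It induces a continuous open surjection of topological spaces
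$$\Gamma \backslash \M \to \Gamma \backslash \Fa ,$$
whose fibers are the Hecke orbits in $\Gamma \backslash \M$.

For a continuous open surjection with locally compact source, some compact subset meets all the fibers if and only if the target is quasi-compact. We apply this to the map above and to $\Fa \to \Gamma \backslash \Fa$. It follows that $\Gamma \backslash \M$ has a compact subset meeting all the Hecke orbits if and only if $\Fa = \Gamma \cdot K$ for some compact subset $K \subset \Fa$. The center of $J$ acts trivially on $\Fa$, and $\Gamma$ is cocompact modulo the center. This last property is thus equivalent to condition (2) of Theorem \ref{main}. By Remark \ref{list}, it holds if and only if $g \leq 2$.
\end{proof}

\end{document}
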